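\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\newcommand{\Lab}{\mathrm{Lab}}
\newcommand{\BL}{\mathrm{BL}}
\newcommand{\ov}[1]{\overline{#1}}

\begin{document}

\title{Clause Learning Without Restarts Does Not Simulate\\
Regular, or Even Ordered, Resolution}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that conflict-driven clause learning (CDCL) without restarts does
not polynomially simulate regular resolution. There are constant-width
formulas with $N$ clauses that have ordered resolution refutations of size
$O(N)$ and constant width, but on which such a solver needs
$2^{\Omega(N^{1/16})}$ conflicts. We assume that the solver completes unit
propagation before each decision and learns asserting clauses. Its decisions,
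learning scheme, backjump levels and deletion of learned clauses are otherwise
arbitrary. It follows that CDCL without restarts and regular resolution are
incomparable. We also prove that $N^{\epsilon}$ restarts do not suffice for a
polynomial simulation of ordered resolution. As a consequence, a solver
allowed $r(t)$ restarts in its first $t$ conflicts can simulate resolution if
and only if $r(t)\ge t^{\Omega(1)}$.
\end{abstract}

\section{Introduction}

Most complete algorithms used for SAT are based on conflict-driven clause
learning (CDCL). A CDCL solver extends a partial assignment by decisions and
unit propagation, learns a clause from each conflict, backjumps, and from time
to time restarts. Pipatsrisawat and Darwiche~\cite{PD} proved that, with
suitable decisions, CDCL polynomially simulates resolution. Atserias, Fichte
and Thurley~\cite{AFT} proved that random decisions suffice for refutations
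of bounded width. Both simulations restart very often. The question of how
much of this power remains without restarts goes back to Beame, Kautz and
Sabharwal~\cite{BKS}. Mull, Pang and Razborov~\cite{MPR} single it out as
arguably the most interesting open problem in the area.

The question has mostly been studied through static proof systems. These
include Van Gelder's pool resolution~\cite{VG} and the systems regRTI and
regWRTI of Buss, Hoffmann and Johannsen~\cite{BHJ}. All of them simulate
regular resolution, so candidates for hard formulas have been sought among
formulas that are hard for regular resolution. Bonet, Buss and
Johannsen~\cite{BBJ} eliminated two such candidates, the guarded graph
tautologies of~\cite{AJPU} and the guarded pebbling tautologies
of~\cite{Urq}, by giving short regRTI refutations. Buss and
Ko{\l}odziejczyk~\cite{BK} did the same for the Stone tautologies. Buss and
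Thapen~\cite{BT} have since proposed a candidate whose short refutations are
all highly irregular.

Two other lines of work bear on the question. Clause learning without restarts
can simulate resolution if extra variables and clauses are first added to the
formula~\cite{HBPV,BHJ,BS}. On the other hand, Li et al.~\cite{Li}, building
on Vinyals~\cite{Vin}, proved that restarts give exponential speedups for
certain fixed decision heuristics. Their lower bounds do not apply when the
decisions are chosen optimally.

The static systems simulate a regular refutation by traversing it depth first.
A solver that follows this traversal may have to ignore conflicts that the
refutation does not use. Actual solvers stop at the first conflict and learn
an asserting clause. The present paper shows that this difference is decisive:
formulas that are hard for CDCL without restarts can be found well inside
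regular resolution.

Our first main result (Theorem~\ref{thm:main}) is an exponential lower bound
for CDCL without restarts, on formulas with \emph{ordered} refutations of
linear size and constant width. It holds for every choice of decisions. Thus
the simulations of~\cite{PD} and~\cite{AFT} both fail without restarts, which
answers the question of~\cite{MPR} for solvers that learn asserting clauses.
Such solvers also fail to simulate the static systems used to model them. It
is known that clause learning without restarts can be much stronger than
regular resolution~\cite{BKS,BBJ,BS}; we conclude that the two are
incomparable (Corollary~\ref{cor:incomp}).

Our second main result (Theorem~\ref{thm:few}) concerns the number of
restarts. For some $\epsilon>0$, there are formulas of size $N$ with
polynomial size ordered refutations on which CDCL with $N^\epsilon$ restarts
needs $N^{\Omega(\log N)}$ conflicts. This determines which bounds on the
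restart rate permit a simulation of resolution
(Corollary~\ref{cor:budget}). In particular, the geometric restart schedules
that have been used in practice (see~\cite{HH}) do not permit one.

The idea is as follows. We start with a formula whose ordered refutation
proceeds through many layers, proving in each layer one lemma for every cell
and every ``label''. We reserve a label for each literal~$d$, and add as an
axiom $L\lor\ov d$ for every lemma $L$ with that label. The refutation does not
use these \emph{blocking clauses}. But while $d$ is on the trail, a solver
cannot learn $L$ or any weakening of it, because the blocking clause would
have fired before the last decision. The solver can use the blocking clause in
place of~$L$, but then $\ov d$ enters the clauses it learns. Every label is
needed in every layer, so a clause that makes much progress depends on the
whole trail, and the search becomes tree-like. One difficulty remains, since
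backjumps can imitate restarts~\cite{BS}. We control them by substituting a
majority or parity function for each variable.

Several ingredients come from earlier work. The fact that an asserting clause
always adds to the power of unit propagation is central to~\cite{PD,AFT},
where it gives upper bounds; we use it for a lower bound. Tying axioms to
unrelated variables is reminiscent of the guards of~\cite{AJPU,Urq}. We also
use substitution~\cite{BenS}, random restrictions that eliminate wide
clauses~\cite{BP}, and an adversary argument in the style of~\cite{Pud,AD}.

Our results have two limits that should be stated. First, they concern
asserting clauses. They do not cover the greedy proofs of~\cite{BBJ}, in which
any clause of an input derivation can be learned, and our formulas are easy
for pool resolution. Second, when restarts are allowed our bound is only
quasipolynomial.

Section~\ref{sec:prelim} defines CDCL and the formulas, and states the
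theorems. Section~\ref{sec:upper} gives the ordered refutations.
Section~\ref{sec:adv} proves the lemma on which both lower bounds rest.
Sections~\ref{sec:norestart} and~\ref{sec:few} apply it to solvers with no
restarts and with few restarts. Section~\ref{sec:cor} proves the corollaries.

\section{Preliminaries and blocked labeling formulas}\label{sec:prelim}

We write $[m]=\{1,\dots,m\}$, and logarithms are to base~2. A \emph{clause}
is a set of literals on distinct variables, read as a disjunction. Its
\emph{width} is its cardinality. An \emph{assignment} is a set of literals on
distinct variables, read as being true; it may be partial. If $X$ is a clause
or an assignment, $\ov X$ is the set of negations of its members. A clause is
\emph{falsified} by an assignment if all its literals are false. It is
\emph{unit} if one literal is unassigned and all the others are false.

\begin{definition}
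A \emph{resolution refutation} of a set $F$ of clauses derives the empty
clause from $F$ by the rule that infers $C\lor D$ from $C\lor x$ and
$D\lor\ov x$. Its \emph{size} is its number of clauses, and its \emph{width}
is their maximum width. It is \emph{regular} if no path resolves twice on a
variable. It is \emph{ordered} if there is a linear order of the variables in
which the resolved variables strictly increase along every path from an axiom
to the empty clause.
\end{definition}

Ordered refutations are regular. \emph{Unit propagation} repeatedly adds to an
assignment the unassigned literal of a unit clause. A clause $D$ \emph{follows
by unit propagation} from a set $\Delta$ of clauses if unit propagation with
$\Delta$, starting from $\ov D$, falsifies a member of $\Delta$.

\begin{lemma}\label{lem:up}
If $D$ follows by unit propagation from $\Delta$ and $\sigma$ falsifies $D$,
then some clause of $\Delta$ is falsified or unit under $\sigma$.
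\end{lemma}

\begin{proof}
Otherwise, by induction, every literal propagated from $\ov D$ is true
under~$\sigma$. Then $\sigma$ falsifies the clause at which the propagation
ends.
\end{proof}

\begin{definition}
A \emph{CDCL run} on $F$ maintains a set $\Delta$ of clauses, initially $F$,
and a \emph{trail}, initially empty. The trail is a sequence of literals on
distinct variables, some of which are marked as \emph{decisions}. The possible
steps are the following.
\begin{description}
\item[Decide.] If no clause of $F$ is falsified or unit under the trail,
append a literal on an unassigned variable, as a decision.
\item[Propagate.] If a clause of $\Delta$ is unit, append its unassigned
literal.
\item[Conflict.] Suppose a clause of $\Delta$ is falsified and the trail
contains a decision. Let $\tau$ be the part of the trail before the last
decision. Choose a clause $D=D'\lor\ell$ that follows by unit propagation from
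$\Delta$ and is \emph{asserting}: $\tau$ falsifies $D'$, and $\ov\ell$ is on
the trail but not in $\tau$. \emph{Learn} $D$ by adding it to $\Delta$. Cut
the trail just before some decision, so that the remaining prefix still
falsifies $D'$. Then \emph{assert} $\ell$ by appending it, not as a decision.
\item[Restart.] Empty the trail.
\end{description}
The run is a \emph{refutation} if it ends with a falsified clause and no
decision on the trail. We count this as a final conflict, at which the empty
clause is learned. (The empty clause then follows by unit propagation
from~$\Delta$.)
\end{definition}

This model is meant to be generous. It includes the 1UIP and decision learning
schemes, clause minimization, and backjumps to the asserting level or any
later level. It covers every policy for deleting learned clauses, since the
solver is never obliged to use one. Our lower bounds hold for all runs.

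Our upper bounds use only \emph{standard} runs. In a standard run the solver
decides only when no clause of $\Delta$ is falsified or unit. It obtains $D$ by
resolving a falsified clause against clauses that placed literals on the
trail, and it cuts the trail as early as possible. We say that a class of runs
\emph{simulates} a proof system if every formula in $n$ variables with a
refutation of size $L$ in that system has a refutation in the class with
$(n+L)^{O(1)}$ conflicts.

We now define the formulas. A \emph{gadget} is a function
$f\colon\{0,1\}^g\to\{0,1\}$ that can still take both values after any one
input bit is fixed. Given a gadget and an integer~$k$, set
\[
w=4gk,\qquad b=20w,\qquad T=2w^2,\qquad q=20gTb .
\]
A \emph{cell} is a pair $v=(t,i)$ with $0\le t\le T$ and $i\in[b]$. Its
\emph{layer} is~$t$. The \emph{root} is $v_0=(0,1)$. A \emph{label} is an
element of $[q]^2$, and $\lambda_0=(1,1)$.

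A \emph{pointer} $Y$ with range $m$ consists of variables
$Y_1,\dots,Y_{m-1}$. For $a\in[m]$, let $[Y=a]$ be the conjunction
$Y_{a-1}\land\ov{Y_a}$, with $Y_0$ and $\ov{Y_m}$ omitted. For each $a$ there
is an assignment that satisfies $[Y=a]$ and no other such conjunction.

Each cell $v$ has the following \emph{base variables}: $A_{v,a}$ and $B_{v,a}$
for $a\in[q]$, a pointer $P_v$ with range $b$, and pointers $P'_v$ and $P''_v$
with range $q$. For a cell $v$ in layer $t$, labels $\lambda=(a,a')$ and
$\mu=(c,c')$, and a cell $u=(t+1,j)$, put
\begin{align*}
H_v(\lambda)&:=A_{v,a}\land B_{v,a'}
 &&\text{(``$v$ has label $\lambda$''),}\\
\Pi_v(u,\mu)&:=[P_v=j]\land[P'_v=c]\land[P''_v=c']
 &&\text{(``$v$ points to $(u,\mu)$'').}
\end{align*}

\begin{definition}
The \emph{labeling formula} $\Lab$ consists of the following clauses.
\begin{itemize}
\item[$(\alpha)$] The two unit clauses expressing $H_{v_0}(\lambda_0)$.
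\item[$(\beta)$] The two clauses expressing
$H_v(\lambda)\land\Pi_v(u,\mu)\to H_u(\mu)$, for all cells $v$ in layers
$t<T$, all $u$ in layer $t+1$, and all labels $\lambda,\mu$.
\item[$(\gamma)$] The clause $\lnot H_v(\lambda)$, for all $v$ in layer $T$
and all $\lambda$.
\end{itemize}
\end{definition}

Next we replace each base variable by $g$ new variables, called its
\emph{bits}. The value of the base variable is $f$ applied to its bits. An
assignment to bits \emph{forces} a base variable to a value if all its
completions give that value. An assignment or clause \emph{touches} a base
variable, or a cell, if it involves one of its bits. For a clause $C$ on base
variables, $C^f$ is the set of clauses $\ov\kappa$, where $\kappa$ assigns
exactly the bits of the variables in $C$ and makes $C$ false.

The number $n$ of bits is at most $5g(T+1)bq$, so $2n<q^2$. We may therefore
fix an injection $d\mapsto\lambda(d)$ from the literals on bits to the labels
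other than~$\lambda_0$.

\begin{definition}
The \emph{blocked labeling formula} $\BL(k,f)$ consists of the clauses in
$C^f$ for all $C\in\Lab$, together with the following \emph{blocking clauses}.
\begin{itemize}
\item[$(\delta)$] $\ov\kappa\lor\ov d$, for every cell $v$, every literal $d$
on a bit outside $v$, and every partial assignment $\kappa$ to the bits of the
two variables in $H_v(\lambda(d))$ that forces both to be true.
\end{itemize}
\end{definition}

\begin{theorem}\label{thm:upper}
The formula $\BL(k,f)$ has width at most $9g$ and at most $2^{O(g)}k^{16}$
clauses. It has an ordered resolution refutation of size $2^{O(g)}k^{16}$ and
width at most $10g$. For fixed $f$, it has $\Theta(k^{16})$ clauses.
\end{theorem}

Our main results are the next two theorems.

\begin{theorem}\label{thm:main}
Let $f$ be the majority function on seven bits. For all sufficiently
large~$k$, every CDCL refutation of $\BL(k,f)$ without restarts has at least
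$2^{k-2}$ conflicts.
\end{theorem}

\begin{theorem}\label{thm:few}
Let $f$ be the parity function on $g=\lfloor(\log k)/8\rfloor$ bits. For all
sufficiently large~$k$, every CDCL refutation of $\BL(k,f)$ with at most
$\sqrt k$ restarts has more than $2^{g^2}$ conflicts.
\end{theorem}

In terms of the number $N$ of clauses, the first bound is
$2^{\Omega(N^{1/16})}$. In Theorem~\ref{thm:few} we have $N=k^{\Theta(1)}$, so
the second bound is $N^{\Omega(\log N)}$.

\begin{corollary}\label{cor:incomp}
CDCL without restarts and regular resolution are incomparable, with
exponential separations in both directions. CDCL without restarts does not
simulate ordered resolution, pool resolution, regRTI or regWRTI.
\end{corollary}

A \emph{restart budget} is a nondecreasing function
$r\colon\mathbb N\to\mathbb N$. A run \emph{obeys} $r$ if, whenever it has had
$t$ conflicts, it has made at most $r(t)$ restarts.

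\begin{corollary}\label{cor:budget}
The following are equivalent for a restart budget $r$.
\begin{itemize}
\item[\rm(a)] Standard CDCL runs obeying $r$ simulate resolution.
\item[\rm(b)] CDCL runs obeying $r$ simulate ordered resolution.
\item[\rm(c)] There is $\epsilon>0$ such that $r(t)\ge t^\epsilon$ for all
sufficiently large $t$.
\end{itemize}
\end{corollary}

A geometric restart schedule obeys a budget with $r(t)=O(\log t)$, so it
fails~(b).

\section{Ordered refutations}\label{sec:upper}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Clauses of $\Lab$ have width at most~9. There are $2Tb^2q^4$ clauses of
type~$(\beta)$, which is $\Theta(k^{16})$ for fixed~$g$. There are at most
$(T+1)b\cdot 2n\cdot 3^{2g}$ blocking clauses, each of width at most $2g+1$.
The bounds on the formula follow.

We first refute $\Lab$ by deriving all the clauses $\lnot H_v(\lambda)$, one
layer at a time. For layer $T$ they are axioms. Let $v$ be in layer $t<T$, let
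$u$ be in layer $t+1$, and let $\mu=(c,c')$. Resolve $\lnot H_u(\mu)$ with the
two corresponding clauses of type $(\beta)$, first on $A_{u,c}$ and then on
$B_{u,c'}$. This gives
\[
\lnot H_v(\lambda)\lor\lnot\Pi_v(u,\mu).
\]
For any pointer $Y$ with range $m$, the clauses $C\lor\lnot[Y=a]$, $a\in[m]$,
are
\[
C\lor Y_1,\qquad C\lor\ov{Y_1}\lor Y_2,\qquad\dots,\qquad C\lor\ov{Y_{m-1}} .
\]
They yield $C$ by resolving on $Y_1,\dots,Y_{m-1}$ in turn. Eliminating
$P''_v$, $P'_v$ and $P_v$ in this way gives $\lnot H_v(\lambda)$. Finally,
resolve $\lnot H_{v_0}(\lambda_0)$ with the clauses~$(\alpha)$, first on
$A_{v_0,1}$.

This refutation has size $O(Tb^2q^4)$ and width at most~9. It is ordered: take
the layers from $T$ down to~0, and within a layer take the variables of $P''$,
$P'$, $P$, $A$ and $B$, in that order and by increasing index.

Now derive all of $C^f$ for every clause $C$ of this refutation. Suppose $C$
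is the resolvent of $C_1\lor X$ and $C_2\lor\ov X$, and let
$\ov\kappa\in C^f$. For each assignment $\xi$ to all the bits of $X$, the
assignment $\kappa\cup\xi$ falsifies a member of $(C_1\lor X)^f$ or of
$(C_2\lor\ov X)^f$, and that member contains $\ov\xi$. Resolve these $2^g$
clauses in a complete binary tree, taking the bits of $X$ in a fixed order.
Since $f$ is not constant, the result is $\ov\kappa$. The new refutation is
ordered, has width at most $10g$, and is larger by a factor $2^{O(g)}$.
\end{proof}

\section{An adversary for blocked conflicts}\label{sec:adv}

We describe a run by its \emph{search forest}. The start of the run and each
restart create a root, which represents the empty trail. Appending a literal
creates a new \emph{node}, a child of the node that represents the preceding
part of the trail. We denote a node by the trail it represents, although
different nodes may represent the same trail. A node is \emph{alive} from its
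creation until one of its literals is removed or a restart occurs.

A child can be removed while its parent stays alive only if the child's last
literal is a decision. The next child then ends in an asserted literal. Hence
every node has at most two children. If it has two, the first ends in a
decision and the second in an asserted literal.

Let $J(\pi)$ be the set of conflicts that occur while the node $\pi$ is alive,
including the one that removes it, if any. This is an \emph{interval}, that
is, a set of consecutive conflicts. Each conflict occurs at its own leaf of
the forest. Thus $|J(\pi)|\le1$ if $\pi$ is a leaf, and otherwise $J(\pi)$ is
the disjoint union of the intervals of the children of~$\pi$.

\begin{definition}
A literal $d$ \emph{blocks} an interval $J$ if, at every conflict of $J$
except possibly the last, $d$ is on the trail before the last decision.
\end{definition}

The last literal $d$ of a node $\pi$ blocks $J(\pi)$. Indeed, a conflict at
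which $d$ does not precede the last decision either removes $d$ or ends the
run.

\begin{definition}
A \emph{chain} of length $m\ge1$ is a sequence of cells $v_0,v_1,\dots,v_m$
that starts at the root and has $v_t$ in layer~$t$. Its \emph{tip} is $v_m$. A
chain gives \emph{intended values} to the base variables of all cells except
the tip. For $t<m$, the cell $v_t$ has the label $\lambda_0$ and no other, and
points to $(v_{t+1},\lambda_0)$ and nothing else. All base variables of cells
outside the chain are false.

An assignment $\rho$ is \emph{admissible} if it touches at most $k$ cells, and
there is a chain of length at most $k+1$ such that $\rho$ does not touch the
tip and forces no base variable to differ from its intended value.
\end{definition}

Extending a chain by one cell affects the intended values only in the old tip
and the new tip. The following lemma holds for every gadget, and for runs with
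or without restarts.

\begin{lemma}\label{lem:adv}
Let $k$ be sufficiently large, and consider an initial segment of a run on
$\BL(k,f)$ with at most $2^k$ conflicts. Let $\rho$ be admissible. Suppose the
conflicts of the segment can be partitioned into at most $w$ intervals, each
of which is a single conflict or is blocked by a literal that is false
under~$\rho$. Then $\rho$ falsifies no clause of $\BL(k,f)$ and no clause
learned in the segment.
\end{lemma}

\begin{proof}
Fix a chain of length $m\le k+1$ that witnesses admissibility. Assuming that
$\rho$ falsifies a learned clause, we shall move forever from one learned
clause to an earlier one, which is absurd.

\medskip\noindent\emph{A random restriction.}
Call a cell \emph{fixed} if $\rho$ touches it or if it is a cell of the chain
other than the tip. Extend $\rho$ to all bits of the fixed cells so that their
base variables have the intended values. Declare each remaining cell other
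than the tip \emph{dead} with probability $1/2$, independently. For each base
variable of a dead cell, choose uniformly one of the $2g$ literals on its
bits, and set the bits so that this literal is true and the base variable is
false. This is possible since $f$ is a gadget. Let $\sigma_0$ be the resulting
assignment. The cells that are neither fixed nor dead are \emph{live}; the tip
is one of them.

Suppose a clause touches more than $w$ cells that are not fixed. At least $w$
of them differ from the tip, and each of these independently makes the clause
true with probability at least $1/(4g)$. So the clause is left unsatisfied
with probability at most $e^{-w/(4g)}=e^{-k}$. Also, each layer has at least
$b-k-1\ge16w$ cells that are neither fixed nor the tip. By the Chernoff bound,
fewer than $4w$ of these are live with probability at most $e^{-w}$. Since
$2^ke^{-k}+(T+1)e^{-w}<1$ for large~$k$, we can fix $\sigma_0$ so that:
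\begin{itemize}
\item[(R1)] every layer has at least $4w$ live cells;
\item[(R2)] every clause learned in the segment that is not satisfied by
$\sigma_0$ touches at most $w$ live cells.
\end{itemize}

\noindent\emph{Positions.}
A label is \emph{allowed} if it is $\lambda_0$, or is $\lambda(d)$ for a
literal $d$ that is false under~$\rho$. Consider an extension of $\sigma_0$
that assigns all or none of the bits of each cell. An assigned cell is
\emph{on} if it has a label, and \emph{off} otherwise. The extension is a
\emph{position} if the following hold.
\begin{itemize}
\item[(P1)] Every cell $v$ that is on lies in a layer less than $T$. It has
exactly one label, which is allowed. It points to exactly one pair $(u,\mu)$,
and $\mu$ is allowed. We say that $v$ \emph{requests} $u$ with label $\mu$.
\item[(P2)] A requested cell is either unassigned, or on with the requested
label.
\item[(P3)] No cell is requested by two cells.
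\end{itemize}
The \emph{depth} of a position is the largest layer that contains a cell which
is on or requested. The assignment $\sigma_0$ is a position of depth~$m$.

No position falsifies a clause of $\BL(k,f)$. The clauses coming from
$(\alpha)$ hold because the root is fixed. Those coming from $(\beta)$ and
$(\gamma)$ are not falsified, by (P1) and (P2). If a blocking clause were
falsified, a cell would have label $\lambda(d)$ while $d$ is true. But
$\lambda(d)$ would then be allowed, so $d$ would be false. In particular,
$\rho$ falsifies no clause of $\BL(k,f)$.

Suppose now that a position of depth less than $T$ falsifies a clause $D$
learned in the segment, and let $\mu$ be an allowed label. We define a
\emph{move}, in two parts, which produces a position that falsifies a clause
learned before~$D$.

\medskip\noindent\emph{First part: trimming.}
Call a live cell $v$ an \emph{anchor} if it is on, with label $\lambda$ say,
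and $\ov D$ by itself forces both variables of $H_v(\lambda)$ to be true.
Unassign all live cells that $D$ does not touch. Then, as long as some live
cell is on but is neither requested nor an anchor, turn it off. To do so, take
one of its two true label variables that $\ov D$ does not force, and make it
false by changing bits that do not occur in~$D$.

These operations preserve (P1)--(P3) and keep $D$ falsified. They create no
new labels or requests, so they do not increase the depth. By (R2), at most
$w$ live cells remain assigned. Every live cell that is still on is an anchor
or is requested. Start from any cell that is on or requested, and pass
repeatedly to the cell requesting it. We reach an anchor within $w$ steps, or
a fixed cell within $w+1$ steps. Fixed cells that are on lie in layers less
than~$m$. Hence:
\begin{itemize}
\item[($*$)] if $h\ge m$ and all anchors lie in layers at most $h$, then the
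trimmed position has depth at most $h+w$.
\end{itemize}

\noindent\emph{Second part: extending.}
By Lemma~\ref{lem:up}, some clause $E$ that is an axiom or was learned before
$D$ is falsified or unit under the trimmed position. If $E$ is falsified, we
leave the position as it is. Otherwise the unassigned literal $e$ of $E$ lies
in an unassigned live cell~$v$, which we now assign.

If $v$ is not requested, make all its base variables false. If $v$ is
requested, give it just the requested label, and let it point just to
$(u,\mu)$. Here $u$ is a live cell of the next layer that is neither assigned
nor requested. Such a cell exists by (R1), since at most $w$ live cells are
assigned and at most $w+1$ are requested. In either case, choose the bits of
$v$ so that they give these values and make $e$ false. This is possible since
$f$ is a gadget.

The result is a position that falsifies $E$. Therefore $E$ is not an axiom,
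and so was learned before~$D$. The depth has grown by at most one in this
part, and the only new request, if any, has label~$\mu$.

\medskip\noindent\emph{Bounding the depth.}
Suppose $\rho$ falsifies a learned clause. Start from this clause and the
position~$\sigma_0$, and make moves repeatedly. If the current clause was
learned in an interval $J$ of the partition, we say that the move is made
in~$J$. We use $\mu=\lambda_0$ if $J$ is a single conflict. Otherwise we use
$\mu=\lambda(d)$, where $d$ blocks $J$ and is false under~$\rho$. Each move
leads to an earlier conflict, so the moves made in $J$ are consecutive.

Suppose the depth is at most $h$ before the first move in $J$, where $h\ge m$.
We claim that it is at most $h+w+1$ after every move in $J$. After the first
move it is at most $h+1$.

Consider a later move in $J$, at a clause $D=D'\lor\ell$ with asserted
literal~$\ell$. The conflict at which $D$ was learned is not the last one
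of~$J$. So $d$ belongs to the part $\tau$ of the trail that preceded the last
decision at that conflict. Suppose an anchor $v$ had label $\lambda(d)$. The
bit of $d$ lies in a fixed cell, and hence outside~$v$. There is therefore a
blocking clause $\ov\kappa\lor\ov d$ with $\ov\kappa\subseteq D$. Now $\tau$
falsifies $\ov d$ and $D'$, and leaves $\ell$ unassigned. So this blocking
clause is falsified or unit under~$\tau$. This is impossible, because the
solver made a decision when its trail was~$\tau$.

Thus no anchor has label $\lambda(d)$. But every cell that is on in a layer
beyond $h$ got its label from a request made in~$J$, and so has label
$\lambda(d)$. Hence all anchors lie in layers at most~$h$. By ($*$), the depth
is at most $h+w$ after trimming, and at most $h+w+1$ after extending. This
proves the claim.

There are at most $w$ intervals, so the depth never exceeds
$m+w(w+1)$, which is less than~$T$. Hence another move is always possible.
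This is the desired contradiction.
\end{proof}

\section{Clause learning without restarts}\label{sec:norestart}

In this section $f$ is the majority of seven bits, so $w=28k$. We show that a
large part of the search tree looks like a DPLL search with no propagation and
no learning. The majority function supplies a margin which rules out every
backjump that does more than flip a decision.

Relative to a chain, a literal is \emph{wrong} if it gives its bit a value
different from the intended value of its base variable.

\begin{definition}
An assignment is \emph{$s$-safe} if it touches at most $s$ base variables, and
there is a chain of length at most $s+1$ such that the assignment does not
touch the tip and contains at most one wrong literal for each base variable.
It is \emph{safe} if it is $(k-2)$-safe.
\end{definition}

The empty assignment is $0$-safe. Subsets of safe assignments are safe, so the
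ancestors of a safe node are safe.

\begin{lemma}\label{lem:safe}
Let $\pi$ be $s$-safe, where $s\le k-2$.
\begin{itemize}
\item[\rm(a)] Every assignment obtained by adding at most two literals to
$\pi$ is admissible.
\item[\rm(b)] Let $x$ be an unassigned bit. If $\pi$ touches the base variable
of $x$, then one of $\pi\cup\{x\}$ and $\pi\cup\{\ov x\}$ is $s$-safe.
Otherwise both are $(s+1)$-safe.
\end{itemize}
\end{lemma}

\begin{proof}
If a new literal lies in the tip, extend the chain by a cell that the enlarged
assignment does not touch. This is possible since $b>k$. In (a), each base
variable now has at most three wrong bits out of seven, so none is forced to
differ from its intended value. In the first case of (b), $x$ is not in the
tip, and we choose the literal that is not wrong. In the second case, $x$ is
the only assigned bit of its base variable.
\end{proof}

\begin{lemma}\label{lem:flip}
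Let $k$ be sufficiently large. Consider a run on $\BL(k,f)$ with no restarts
and at most $2^k$ conflicts, and let $\pi$ be a safe node.
\begin{itemize}
\item[\rm(a)] If a decision $d$ is made at $\pi$ and is later removed, then
the conflict that removes it leaves the trail $\pi\,\ov d$.
\item[\rm(b)] When the trail is $\pi$, no clause of $\Delta$ is falsified or
unit.
\end{itemize}
\end{lemma}

\begin{proof}
We first show that a conflict which removes a decision $d$ made at a safe node
$\pi$ asserts~$\ov d$. Take the earliest conflict for which this fails, and
write $\pi=\ell_1\cdots\ell_p$. Note that $p\le7(k-2)$.

A conflict that occurred before the creation of $\pi$ lies in $J(\pi')$, where
$\pi'$ is the first child of some node $\ell_1\cdots\ell_{i-1}$ whose second
child is $\ell_1\cdots\ell_i$. By the choice of the earliest failure, the last
literal of $\pi'$ is $\ov{\ell_i}$. Thus:
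\begin{itemize}
\item[($\dagger$)] the conflicts before the creation of $\pi$ are partitioned
into at most $p$ intervals, each blocked by a literal that is false
under~$\pi$.
\end{itemize}
The remaining conflicts, up to and including the failing one, form the
interval $J(\pi d)$, which is blocked by~$d$.

Let $D'\lor\ell$ be the clause learned at the failing conflict, where
$\ell\ne\ov d$ is the asserted literal. The trail is cut to a prefix of $\pi$,
so $\pi$ falsifies $D'$. The literal $\ov\ell$ was on the trail at or after the
last decision, and hence after $\pi$. Also $\ell\neq d$, since $\ov\ell$ and
$d$ were both on the trail. So
\[
\rho=\pi\cup\{\ov\ell,\ov d\}
\]
is an assignment. It is admissible by Lemma~\ref{lem:safe}(a). It falsifies the
learned clause, and it falsifies the literals that block the at most $p+1\le w$
intervals above. This contradicts Lemma~\ref{lem:adv}.

So the conflict that removes $d$ asserts $\ov d$. It cannot also remove an
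earlier decision $d'$. That decision was made at a safe node too, so the
conflict would have to assert $\ov{d'}$ as well. This proves~(a).

It follows that ($\dagger$) holds for every safe node $\pi$. A clause that is
falsified or unit under $\pi$ is falsified by $\pi$ together with at most one
more literal. By Lemmas~\ref{lem:safe}(a) and~\ref{lem:adv}, $\Delta$ contains
no such clause when the trail is $\pi$. This proves~(b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Consider a refutation without restarts. We may assume that it has at most
$2^k$ conflicts. Let $\pi$ be a safe node. By Lemma~\ref{lem:flip}(b), the run
cannot propagate, have a conflict, or end at~$\pi$. So it makes a
decision~$d$. The final trail has no decision, so $d$ is eventually removed.
By Lemma~\ref{lem:flip}(a), $\pi$ has the two children $\pi d$ and $\pi\ov d$.
In particular, $J(\pi)$ is nonempty.

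We show that $|J(\pi)|\ge2^{k-2-s}$ whenever $\pi$ is $s$-safe and $s\le k-2$,
by downward induction on the length of~$\pi$. For $s=k-2$ this has just been
shown. For $s<k-2$, Lemma~\ref{lem:safe}(b) says that one child of $\pi$ is
$s$-safe or both are $(s+1)$-safe. Either way the bound follows from the
induction hypothesis. The root is $0$-safe, so the run has at least $2^{k-2}$
conflicts.
\end{proof}

\section{Clause learning with few restarts}\label{sec:few}

With restarts, the proof of Lemma~\ref{lem:flip} breaks down, since clauses
learned before a restart may support other backjumps. The two children of a
node then need not end in complementary literals, and one assignment can
satisfy many branches. With the parity gadget, a random assignment still
satisfies few branches on average.

\begin{proof}[Proof of Theorem~\ref{thm:few}]
Suppose a refutation has at most $\sqrt k$ restarts and at most
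$2^{g^2}\le2^k$ conflicts. Discard from its search forest all nodes $\pi$ for
which $J(\pi)$ is empty. The number of remaining nodes of length $j$ is at
most
\begin{equation}\label{eq:count}
\min\bigl\{(\sqrt k+1)\,2^j,\ 2^{g^2}\bigr\}.
\end{equation}
The first bound holds because each node has at most two children. The second
holds because nodes of equal length have disjoint intervals.

We build a random assignment and a chain together. The chain initially has
length one. To \emph{sample} a cell, first extend the chain if the cell is the
tip, using a cell of the next layer that has not been sampled. Then choose the
bits of each base variable of the cell uniformly and independently among the
strings whose parity is the intended value.

Initially the roots of the forest are \emph{reached}. To \emph{process} a
reached node, sample the cells that contain the last literals of its children,
unless they have been sampled already. The children whose last literals are
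true become reached. Process reached nodes, once each and in a fixed order of
priority, until none is left or $\lfloor k/2\rfloor$ have been processed. At
most $k$ cells are sampled. So the chain can always be extended, its length is
at most $k+1$, and its tip is never sampled. The resulting assignment $\rho$
is therefore admissible.

For the analysis, extend $\rho$ to a total assignment $\rho^*$ by choosing all
other bits uniformly at random. Condition on everything that happens before a
given cell receives its values. Then the bits of its base variables are
independent strings, each uniform or uniform subject to a given parity. Hence
$i$ specified literals on distinct bits of one base variable are all true with
probability $2^{-i}$ if $i<g$, and at most $2^{1-g}$ if $i=g$. Each cell
receives its values once, so these conditional bounds multiply, even though the
order of the cells depends on earlier outcomes. A node $\pi$ of length $j$
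contains all the bits of at most $j/g$ base variables. Thus
\[
\Pr[\pi\subseteq\rho^*]\le 2^{-j+j/g}.
\]
Use the first bound of~\eqref{eq:count} for $j\le2g^2$, and the second for
larger~$j$. Since $g\ge2$ and $2^{2g}\le k^{1/4}$, the expected number of
nodes contained in $\rho^*$ is at most
\[
(2g^2+1)(\sqrt k+1)\,2^{2g}+\sum_{j>2g^2}2^{g^2-j/2}
=O(k^{3/4}\log^2k).
\]
For large $k$ we can therefore fix an outcome in which this number is less
than $\lfloor k/2\rfloor$. Every reached node is contained in $\rho^*$, so in
this outcome every reached node is processed.

Follow the branch from a root to any conflict. Either it ends in a reached
leaf, or it passes through a child $\pi'$ of a reached node whose last literal
is false under~$\rho$. That literal blocks $J(\pi')$. So all the conflicts are
partitioned into single conflicts and intervals blocked by literals false
under~$\rho$. Each reached node contributes at most two parts, so there are at
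most $k\le w$ parts. But $\rho$ falsifies the empty clause, which is learned at
the final conflict. This contradicts Lemma~\ref{lem:adv}.
\end{proof}

\section{Incomparability and restart budgets}\label{sec:cor}

The corollaries need the simulation of resolution from~\cite{PD,AFT}. We
recall it in a form that tolerates arbitrary work between its steps.

A set $\Delta$ \emph{absorbs} a clause $C$ at $\ell\in C$ if unit propagation
from $\ov{C\setminus\{\ell\}}$ yields $\ell$ or a falsified clause. It absorbs
$C$ if it does so at every literal of $C$. Members of $\Delta$ are absorbed,
and adding clauses preserves absorption. If two clauses are absorbed, their
resolvent follows by unit propagation.

Fix a resolution refutation of size $L$ of a formula in $n$ variables. Suppose
the trail has no decisions and propagation has finished without a conflict.
Then some nonempty clause of the refutation is not absorbed. Let $C$ be the
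first such clause, and suppose it is not absorbed at $\ell$. Note that $C$
follows by unit propagation from $\Delta$.

In a \emph{round}, the solver takes the literals of $C\setminus\{\ell\}$ in
turn. If the literal is unassigned, the solver decides its negation and
propagates. Since $C$ is not absorbed at $\ell$, no conflict occurs and no
literal of $C$ becomes true. By Lemma~\ref{lem:up}, $\ell$ does not become
false either. The solver now decides $\ov\ell$. By Lemma~\ref{lem:up} again,
propagation leads to a conflict. The solver learns the negations of the
decisions on which the conflict depends. This is an asserting subclause of $C$
that contains $\ell$, so $C$ is now absorbed at~$\ell$. Consequently, a run can
contain at most $nL$ rounds, whatever happens between them.

\begin{proof}[Proof of Corollary~\ref{cor:incomp}]
Theorems~\ref{thm:upper} and~\ref{thm:main} give an exponential separation of
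CDCL without restarts from ordered resolution, and hence from regular
resolution. Pool resolution, regRTI and regWRTI all simulate regular
resolution \cite[Theorem~3.3]{BHJ}, so the separation applies to them too.

For the other direction we use padding, as in~\cite{BS}. By~\cite{AJPU}, there
are formulas $F$ in $n$ variables that have resolution refutations of size
$L=n^{O(1)}$, but whose regular refutations have size $2^{n^{\Omega(1)}}$. Add
to $F$ the clauses $y_i\lor z_i$ and $y_i\lor\ov{z_i}$, on new variables, for
$i\in[nL]$. Since $y_i$ occurs only positively, the new clauses cannot
contribute to a resolution refutation. The formula thus remains hard for
regular resolution.

The solver performs rounds for the refutation of $F$. After round $i$ it
propagates and handles any further conflicts. There are at most $n$ of these,
since each removes a decision. If a decision remains, the solver decides
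$\ov{y_i}$, finds a conflict, and learns the unit clause $y_i$. The backjump
then removes all decisions, and the next round can begin. This is a standard
refutation with no restarts and $O(n^2L)$ conflicts.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:budget}]
Clearly (a) implies (b).

Assume (b). By Theorem~\ref{thm:upper}, there is an integer $c$ such that, for
all large~$k$, the formula of Theorem~\ref{thm:few} has a refutation that
obeys $r$ and has at most $k^c$ conflicts. For large $k$ we have
$k^c\le2^{g^2}$, so this refutation makes more than $\sqrt k$ restarts. Hence
$r(k^c)>\sqrt k$. Taking $k=\lfloor t^{1/c}\rfloor$ and using monotonicity
gives $r(t)\ge t^{1/(3c)}$ for all large~$t$. This is~(c).

Assume (c), and let a formula in $n$ variables have a resolution refutation of
size~$L$. The solver performs a round after each restart. It then continues in
any standard way until the budget permits another restart. At most $nL$
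restarts are needed, and the budget permits all of them once there have been
$(nL)^{1/\epsilon}+O(1)$ conflicts. So the refutation has at most
$(nL)^{1/\epsilon}+nL+O(1)$ conflicts. This is~(a).
\end{proof}

\end{document}
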